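\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\mO}{\mathcal O}\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}\newcommand{\mD}{\mathcal D}
\newcommand{\mR}{\mathcal R}\newcommand{\mB}{\mathcal B}
\newcommand{\mG}{\mathcal G}\newcommand{\Mg}{\mathfrak M_g}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\hgt}{ht}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
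\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Quillen metrics and an arithmetic Witten formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the height, for the Quillen metric, of the moduli space of
semistable bundles of rank two on a curve with good reduction. It does not
depend on the curve, and it is given by an arithmetic version of Witten's
volume formula involving $\zeta'(2),\dots,\zeta'(2g)$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Quillen \cite{Q85} introduced his metric on the determinant line over the space
of holomorphic bundles on a Riemann surface. Through the work of Bismut, Gillet
and Soul\'e \cite{BGS88,GS92}, it became the metric of the arithmetic
Riemann-Roch theorem.

Let $\pi:W\to B$ be a holomorphic map, and let $\xi$ be a holomorphic bundle on
$W$. The Quillen metrics attached to $\xi$ and to its direct image were compared
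by Bismut and Lebeau \cite{BL91} for immersions, by Berthomieu and Bismut
\cite{BerB94} for submersions, and by Ma \cite{Ma23} for branched coverings
contained in a line bundle. Arbitrary projective morphisms are treated in
\cite{BFL14}. Such formulas relate Quillen metrics to arithmetic intersection
numbers, and one then wants to evaluate these numbers for natural metrics. This
has been done mainly when a group action gives the metric in closed form, as for
flag varieties \cite{KK02} and certain Shimura varieties \cite{Ku01,BBK07,JP22}.

Let $X$ be a curve of genus $g\geq2$, and let $M$ be the moduli space of
semistable bundles of rank two with a fixed determinant of degree $d$. Its
dimension is $N=3g-3$. The determinant line $\Theta$ on $M$ carries a canonical
Quillen metric, for which no closed formula is known. Put
$\varepsilon_n=(-1)^{d(n+1)}$. Witten's formula \cite{Wi91,Th94} says that
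\begin{equation}\label{eq:witten}
\frac{c_1(\Theta)^N}{N!}=\frac{2}{(2\pi^2)^{g-1}}
\sum_{n\geq1}\frac{\varepsilon_n}{n^{2g-2}}.
\end{equation}

Assume that $X$ is smooth over the ring of integers of a number field $K$. Such
curves exist in every genus \cite{MB01}. The Quillen metric then defines a height
on the points of $M$ (cf.\ Gasbarri \cite{Ga03}), which is nonnegative by the
arithmetic Bogomolov inequality of Miyaoka, Moriwaki and Soul\'e
\cite{Mo94,So94}. To our knowledge, the height of $M$ itself had not been computed
for any curve of genus $g\geq2$.

Our main result, Theorem \ref{t:main}, computes it for all $g$ and $d$:
\begin{equation}\label{eq:arwitten}
\frac{\widehat c_1(\Theta)^{N+1}}{(N+1)!\,[K:\Q]}
=\frac{2}{(2\pi^2)^{g-1}}\cdot\frac{g-1}{\pi^2}
\sum_{n\geq1}\frac{\varepsilon_n}{n^{2g-2}}
\sum_{\substack{m\geq1\\ m\neq n}}\frac{\log(m/n)}{m^2-n^2}.
\end{equation}
The formula is exact, with no undetermined logarithms of primes, and its right
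side does not depend on $X$. For even $d$, the double series equals
$$\Big(g+\frac12\Big)\zeta'(2g)-\sum_{i=1}^{g-1}\zeta'(2i)\,\zeta(2g-2i).$$
As a consequence, for generic bundles we improve the arithmetic Bogomolov
inequality by an explicit positive constant, which grows linearly with $g$
(Corollary \ref{c:bog}).

We prove (\ref{eq:arwitten}) by degenerating $X$ over $\Z$ to a union of
projective lines. Coverings of $X$ give an integral basis of nonabelian theta
functions. We find their Quillen norms along isomonodromic families of bundles,
where the metric is flat. The maximum principle then makes the estimates uniform
in the level. The abelian model for such a degeneration argument is \cite{MB90}.
The polytope that we use is that of Jeffrey and Weitsman \cite{JW92}. Bases
indexed by its lattice points were studied over $\C$ by Tyurin \cite{Ty99} and
Manon \cite{Man18}. Our asymptotic formula is of the type found by Jimbo
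\cite{Ji82} for tau functions, and the passage from norms of sections to an
integral over a polytope is in the spirit of Witt Nystr\"om \cite{WN14}.

In Section \ref{s1}, we reduce the problem to the study of a pluriharmonic
function on the moduli space of curves. In Section \ref{s2}, we construct the
integral bases. In Section \ref{s3}, we estimate their Quillen norms. In Section
\ref{s4}, we obtain the height.

\section{Quillen metrics on the moduli space}\label{s1}

For a vector bundle $\xi$ on a proper flat family of nodal curves, let
$\lambda(\xi)$ be the inverse of the determinant of its cohomology \cite{KM76}.
If $\chi(\xi)=0$ on the fibres, $\lambda(\xi)$ has a canonical section, which
vanishes exactly where $H^0(\xi)\neq0$. For $E$ of rank two, set
\begin{equation}
\mL(E)=\lambda(\End E)\otimes\lambda(\mO)^{-4}.
\end{equation}

On a compact Riemann surface, a Hermitian metric $h$ on $E$ gives a Quillen
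metric on $\mL(E)$. It depends only on the conformal class of $h$. The virtual
bundle $\End E-\mO^4$ has rank zero and zero first Chern form. So by the anomaly
formula \cite[III]{BGS88}, no K\"ahler metric intervenes, and a variation
$\dot h$ gives
\begin{equation}\label{eq:anom}
(\log\|\cdot\|)^{\textstyle\cdot}
=-2\int\tr\Big[(h^{-1}\dot h)_0\,\frac{i}{2\pi}R^E\Big].
\end{equation}
Here $R^E$ is the curvature and $(\ )_0$ is the traceless part. Using
(\ref{eq:anom}), we also allow continuous metrics with corners along circles,
whose curvature is a measure. If $E=E^+\oplus E^-$ is an orthogonal sum of line
bundles and $J=E^+\otimes(E^-)^{-1}$, Deligne's theorem \cite{De87} gives an
isometry
\begin{equation}\label{eq:del}
\mL(E)\simeq\langle J,J\rangle^{-1}.
\end{equation}

Suppose that on an annulus with coordinate $x$, $E$ has an orthogonal holomorphic
frame $(\eta^+,\eta^-)$ with $\log(|\eta^+|/|\eta^-|)=\chi(\log|x|)$. We call
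$\chi$ the \emph{profile} of $h$, and we put $D(h)=\int\chi'(s)^2ds$. By
(\ref{eq:anom}), if we change the profile and keep its boundary values, then
\begin{equation}\label{eq:profile}
\log\|\cdot\|_h+D(h)\quad\text{does not change.}
\end{equation}

Let $C_i$ be the components of the normalization of a nodal curve. Since
$\det\End(E_x)$ is canonically trivial at each node $x$, we have
\begin{equation}\label{eq:norm}
\mL(E)\simeq\bigotimes_i\mL(E|_{C_i}).
\end{equation}
We use (\ref{eq:norm}) to define the metric on $\mL(E)$ for a nodal curve.

\begin{lemma}\label{l:cont}
If $E$ is a smooth Hermitian holomorphic bundle on a holomorphic family of nodal
curves, then the metric on $\mL(E)$ is continuous.
\end{lemma}

\begin{proof}
Locally on the base, choose an exact sequence $0\to E^+\to E\to E^-\to0$ with
$E^\pm$ line bundles. It gives an isomorphism (\ref{eq:del}) compatible with
(\ref{eq:norm}). By \cite{BGS88,De87}, the logarithm of its norm is the fibre
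integral of a smooth Bott-Chern form. Let $s,s'$ be meromorphic sections of $J$
whose divisors are disjoint and avoid the nodes. Then
$\log\|\langle s,s'\rangle\|=\int\log\|s\|\,c_1(J)+\log\|s'\|(\operatorname{div}s)$.
Both expressions are continuous on the base and additive over the components.
\end{proof}

Let $X\to B$ be a smooth curve of genus $g\geq 2$, and let $\Lambda$ be a line
bundle of degree $d$. Let $\Bun$ be the stack of bundles $E$ of rank two with an
isomorphism $\det E\simeq\Lambda$. The unstable locus has codimension at least $g$
in each fibre. The semistable locus has a moduli scheme $\mM$, projective over $B$
with fibres of dimension $N$, and a power of $\mL$ descends to a relatively ample
line bundle on $\mM$ \cite{Se77,La04,ABBLT}. The formation of $\mM$ commutes with
base change in characteristic zero, and up to a finite homeomorphism in general.
Set $\Theta=\mL^{1/4}$.

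Over an algebraically closed field of characteristic zero,
$\Pic(\Bun)=\Z\Theta$, and for every bundle $\xi$ on $X$ we have
\cite{DN89,BLS98}
\begin{equation}\label{eq:pic}
\lambda(E\otimes\xi)\simeq\Theta^{\operatorname{rk}\xi}.
\end{equation}
We write $\deg\Theta=c_1(\Theta)^N$. The level $k$ will always be a multiple of a
fixed, sufficiently divisible integer $k_0$ with $4\mid k_0$.

Suppose that $B$ is a complex manifold. By \cite{NS65}, each point of $\mM$ is
represented by a Hermitian bundle $E$ with $\End E$ flat, and the fibres of $\mM$
are topologically the spaces of such projectively flat bundles. So the Quillen
metric is a continuous metric on $\Theta$, smooth on the stable locus. If we move
the curve and fix the projective monodromy of $E$, we get a local holomorphic
section of $\mM\to B$. We call it a \emph{leaf}. Every point lies on a leaf.

\begin{prop}\label{p:leaf}
The metric on $\Theta$ is flat along the leaves. On $\mM$ it is plurisubharmonic
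(psh), and $c_1(\Theta,\|\cdot\|)^{N+1}=0$.
\end{prop}

\begin{proof}
By the curvature theorem \cite{BGS88}, $c_1(\mL)$ is the fibre integral of
$-\operatorname{ch}_2(\End E)$. Along a leaf, $\End E$ is flat on the total space
of the curves. This gives the first assertion.

On the stable locus, the curvature $R$ of $\End E$ vanishes on each curve. So
$c_1(\mL)(v,\overline{v'})$ is a constant times
$\int_X\tr[i_vR\wedge i_{\overline{v'}}R]$. If $v$ is tangent to a leaf, then
$i_vR|_X=0$. Thus the leaves are tangent to the kernel of $c_1(\mL)$, which is
positive on the fibres \cite{Q85}. This proves the other assertions on the stable
locus. They extend to $\mM$, since $\mM$ is normal, the metric is continuous, and
Bedford-Taylor products do not charge proper analytic subsets.
\end{proof}

Let $B$ be regular and flat over $\Z$. Then $\mM$ is flat over $B_\Q$ and over the
points of codimension one. So the Deligne pairing
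$\mD=\langle\Theta,\dots,\Theta\rangle$ with $N+1$ factors \cite{De87,El89} is
defined outside codimension two, and extends uniquely to $B$. Sections
$s_0,\dots,s_N$ of $\Theta^k$ without common zero define a finite map to $\PP^N$,
hence a generator $\langle s_0,\dots,s_N\rangle$ of $\mD^{k^{N+1}}$. Such sections
exist locally on $B$, so $\mD$ commutes with base change between such bases. Let
$e^{-\varphi}$ be the Quillen metric on $\Theta^k$, and let
$\psi=\log\max|s_i|$. On a complex fibre $M$, with
$dd^c=\frac i\pi\partial\overline\partial$, we have
\begin{equation}\label{eq:energy}
\log\|\langle s_0,\dots,s_N\rangle\|
=-\sum_{i=0}^N\int_M(\varphi-\psi)(dd^c\varphi)^i(dd^c\psi)^{N-i}.
\end{equation}

\begin{defn}
For $B=\operatorname{Spec}\mO_K$, the arithmetic self-intersection number is
$\widehat c_1(\Theta)^{N+1}=\widehat{\deg}\,\mD$. Set
\begin{equation}
\hgt(\mM)=\frac{\widehat c_1(\Theta)^{N+1}}{(N+1)\,[K:\Q]\,\deg\Theta}.
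\end{equation}
\end{defn}

Let $\Mg$ be the stack of smooth curves over $\Z$, and let $\mB\to\Mg$ be the
stack of pairs $(X,\Lambda)$ of degree $d$. We remove the scalar automorphisms of
$\Lambda$, which act trivially on $(\mM,\Theta)$.

\begin{prop}\label{p:H}
A power $\mD^b$ has a trivialization $\delta$ over $\mB$, unique up to sign. The
function
$$\sH=-\frac{\log\|\delta\|}{b\,(N+1)\deg\Theta}$$
is a pluriharmonic function on $\Mg(\C)$. For a curve over $\mO_K$, $\hgt(\mM)$ is
the mean of the values of $\sH$ at its complex fibres.
\end{prop}

\begin{proof}
Approximate $\varphi$ locally uniformly by smooth psh weights. By
(\ref{eq:energy}) and \cite{Mo99}, the metric on $\mD$ is continuous, and its
curvature is the direct image of $c_1(\Theta,\|\cdot\|)^{N+1}$. By Proposition
\ref{p:leaf}, it is flat.

The mapping class group has finite abelianization, and it has no invariants in
$H^1(X,\Q)$. So $H^1(\Mg(\C),\Q)=H^1(\mB(\C),\Q)=0$. Hence the units on $\mB_\C$
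are constant, and a smooth compactification of $\mB_\C$ has trivial $\Pic^0$. The
first Chern class of an extension of $\mD$ is a rational combination of boundary
divisors. So a power of $\mD$ is trivial over $\C$, and therefore over $\Q$. As
$\mB$ is smooth over $\Z$ with irreducible fibres \cite{DM69}, a rational multiple
of this trivialization is a trivialization over $\Z$.

Finally, a pluriharmonic function is constant on the compact fibres of
$\mB(\C)\to\Mg(\C)$. We get the last assertion by computing
$\widehat{\deg}\,\mD$ with $\delta$.
\end{proof}

After extending $K$, we can tensor the bundles by a line bundle of any degree.
So from now on we take $d=0$ or $d=-1$.

\section{Coverings and canonical sections of determinant lines}\label{s2}

Let $\Gamma$ be a connected trivalent graph with $2g-2$ vertices and $N$ edges.
We write an edge $e$ as a pair of half-edges $(a,a')$. If $d=-1$, we mark one
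half-edge $a_0$. To each vertex $v$ we attach a copy of $\PP^1_\Z$. Its three
half-edges correspond to the points $p_a=0,1,\infty$, with local coordinates
$x_a=x,\,1-x,\,1/x$. Identifying $p_a$ with $p_{a'}$, we get a stable curve $X_0$
over $\Z$.

At each vertex, choose bases $(\mathbf e_a^+,\mathbf e_a^-)$ of $\Z^2$ of
determinant one, with $\mathbf e_a^+=(1,0)$, $(0,1)$, $(1,1)$ respectively. Set
$V_v=\mO^2$, except at the vertex of $a_0$. There we let $V_v\subset\mO^2$ be the
sheaf of sections whose value at $p_{a_0}$ is a multiple of $\mathbf e^+_{a_0}$,
and we change the frame at $a_0$ by
\begin{equation}\label{eq:hecke}
(\mathbf e^+,\mathbf e^-)\longmapsto(x_{a_0}\mathbf e^-,-\mathbf e^+).
\end{equation}
In all cases, let $\ell_a\subset V_{v,p_a}$ be the line spanned by the first
vector of the frame.

Let $I$ be a set of half-edges at $v$ with $|I|\equiv\deg V_v\pmod2$, and put
$m(I)=\frac12(|I|-\deg V_v)-1$. Then $H^1(V_v(m(I)))=0$, and over $\Z$,
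\begin{equation}\label{eq:acyclic}
H^0\big(V_v(m(I))\big)\xrightarrow{\ \sim\ }\bigoplus_{a\in I}V_{v,p_a}/\ell_a.
\end{equation}
For $V_v=\mO^2$, this says that $\mathbf e_a^+\wedge\mathbf e_b^+=\pm1$ for
$a\neq b$. At the marked vertex, the kernel sheaf is the same as that for $\mO^2$
and the symmetric difference of $I$ and $\{a_0\}$.

For $\alpha\in\R^3$, set
\begin{equation}
u_0=1-\frac{\alpha_1+\alpha_2+\alpha_3}2,\qquad
u_i=\frac{\alpha_1+\alpha_2+\alpha_3}2-\alpha_i\quad(i=1,2,3).
\end{equation}
These are barycentric coordinates on the tetrahedron
$T=\{u_0,\dots,u_3\geq0\}\subset[0,1]^3$. For $\alpha=(\alpha_e)\in\R^N$, let
$\alpha_v\in\R^3$ be the triple of its values on the half-edges at $v$, where the
value $\alpha_e$ at $a_0$ is replaced by $1-\alpha_e$.

\begin{defn}
Set
\begin{equation}\begin{split}
P&=\{\alpha\in\R^N:\ \alpha_v\in T\text{ for all }v\},\\
P_k&=\{j\in\Z^N:\ k\,u_i((j/k)_v)\in\Z_{\geq0}\text{ for all }v,i\},
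\qquad n_k=\#P_k.
\end{split}\end{equation}
\end{defn}

The interior $P^\circ$ contains $(\frac12,\dots,\frac12)$, and the points $j/k$
become equidistributed in $P$. The conditions defining $P_k$ are the fusion rules
of $SU(2)$. So the Verlinde formula \cite{Th94} says that, in characteristic
zero,
\begin{equation}\label{eq:verlinde}
\dim H^0(M,\Theta^k)=n_k.
\end{equation}

Let $R$ be the henselization of $\Z[t_1,\dots,t_N]$ along $(t)$, and let
$A=R[1/\prod t_e]$. The ring $R$ is regular, $\Pic R=0$, its maximal ideals are
the $(p,t)$, and its elements are convergent power series. The units of $A$ have
the form $\pm\prod t_e^{m_e}(1+O(t))$.

By \cite{DM69} and Artin approximation, $X_0$ has a versal deformation over $R$
whose parameters are the smoothing parameters of the nodes. Let $X$ be its
pull-back by $t_e\mapsto t_e^2$. Glue the $\det V_v$ by the frames
$\mathbf e^+_a\wedge\mathbf e^-_a$, and lift the result to a line bundle
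$\Lambda$ on $X$. Over $\C$, after choosing signs and making a change of
coordinates $t_e\mapsto t_e(1+O(t))$, the curve $X_t$ is obtained by the plumbing
\begin{equation}
x_ax_{a'}=t_e^2.
\end{equation}
The stack $\Bun$ for $(X,\Lambda)$ is smooth over $R$. Its fibres are
geometrically integral, as one sees for the nodal fibres by passing to the
normalization.

Let $\mG\simeq SL_2^N$ be the scheme of gluings of the $V_v$ at the nodes which
respect the determinants. It parametrizes bundles on $X_0$. Let $\sigma_v$ be a
generator of $\mL(V_v)$ over $\Z$. By (\ref{eq:norm}),
$\sigma=\otimes_v\sigma_v$ trivializes $\mL$ on $\mG$. Given bases
$(\eta_a^+,\eta_a^-)$ of $V_{v,p_a}$ of determinant one with
$\eta_a^+=\nu_a\mathbf e_a^+$, and nonzero $w_e$, we consider the gluing
\begin{equation}\label{eq:glue}
\eta_a^+=w_e\,\eta_{a'}^-,\qquad\eta_a^-=-w_e^{-1}\eta_{a'}^+.
\end{equation}

\begin{prop}\label{p:theta}
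For $j\in P_k$, there is a section $\theta_j$ of $\Theta^k$ on $\Bun$ over $R$
such that, on the bundles (\ref{eq:glue}),
\begin{equation}\label{eq:lead}
\theta_j=\pm\prod_e\Big(\frac{\nu_a\nu_{a'}}{w_e}\Big)^{j_e}
\big(1+O(w)\big)\,\sigma^{k/4}.
\end{equation}
Here $O(w)$ is a polynomial in $w$ without constant term.
\end{prop}

\begin{proof}
We first construct a covering of $\Gamma$ of degree $k$. Above $v$, take $k$
vertices, and label them by the sets $I=\emptyset,\{2,3\},\{1,3\},\{1,2\}$ with
multiplicities $ku_0,\dots,ku_3$. At the marked vertex, replace each $I$ by its
symmetric difference with $\{a_0\}$. We call the half-edges in $I$
\emph{occupied}. Above each half of $e$ there are exactly $j_e$ occupied
half-edges. We join occupied half-edges to occupied ones, and the others to the
others.

Let $X'\to X$ be the semistable model which replaces each node by a projective
line, with two nodes of parameter $t_e$. The covering of $\Gamma$ gives an
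\'etale covering of $X'_0$. On it, take the line bundle which is $\mO(m(I))$ on
the component labelled $I$, trivial on the lines of the occupied edges, and
$\mO(1)$ on the other lines, with gluings defined over $\Z$. These data lift over
$R$ to a map $\pi:Y\to X'\to X$ and a line bundle $F$ on $Y$.

For $E$ in $\mG$, the lines of the unoccupied edges impose no condition on
sections. So the cohomology of $\pi^*E\otimes F$ is computed by the square matrix
\begin{equation}\label{eq:matrix}
\bigoplus_{(v,I)}H^0\big(V_v(m(I))\big)\longrightarrow
\bigoplus_{\text{occupied edges}}\mO^2
\end{equation}
of the matching conditions. In particular $\chi(\pi^*E\otimes F)=0$.

On the generic fibre,
$\lambda(\pi^*E\otimes F)\simeq\lambda(E\otimes\pi_*F)\simeq\Theta^k$ by
(\ref{eq:pic}). Since the fibres of $\Bun$ are integral and $\Pic R=0$, these line
bundles are isomorphic over $R$. Let $\theta_j$ be the image of the canonical
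section. The only units on $\mG$ are $\pm1$, so $\theta_j/\sigma^{k/4}$ is the
determinant of (\ref{eq:matrix}) up to sign.

Write a section at $p_a$ as $s_a^+\eta_a^++s_a^-\eta_a^-$. An occupied edge
contributes the two rows
$$s_{a'}^--w_es_a^+,\qquad w_e^{-1}(s_a^-+w_es_{a'}^+).$$
Take out the factors $w_e^{-1}$ and set $w=0$. As
$s_a^-=\nu_a\,\mathbf e_a^+\wedge s$, we are left with the maps
(\ref{eq:acyclic}), the row of $a$ being multiplied by $\nu_a$. This gives
(\ref{eq:lead}).
\end{proof}

The pairs $(k,j)$ form a finitely generated normal semigroup. We keep the sections
just constructed for a finite set of generators, and we redefine every other
$\theta_j$ as a monomial in them. Then (\ref{eq:lead}) still holds. Let
$\mR=\bigoplus_k\mR_k$ with $\mR_k=H^0(\Bun,\Theta^k)$.

\begin{prop}\label{p:basis}
The $\theta_j$, $j\in P_k$, form a basis of $\mR_k$ over $R$, and
$\mM_A=\Proj(\mR\otimes A)$. After replacing $k_0$ by a multiple, there are
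$s_0,\dots,s_N\in\mR_{k_0}$ such that $\mR$ is free over $R[s_0,\dots,s_N]$, with
a finite homogeneous basis $(y_i)$.
\end{prop}

\begin{proof}
By (\ref{eq:lead}) with $\nu=1$, the $\theta_j$ are linearly independent on the
fibre of $\Bun$ at each maximal ideal $\mathfrak m=(p,t)$. So their matrix of
values is invertible at $n_k$ suitable geometric points of this fibre. By
smoothness, these points lift to the strict henselization of $R_{\mathfrak m}$.
By (\ref{eq:verlinde}), a section over $R$ (resp.\ $A$) is a combination of the
$\theta_j$ with coefficients in the fraction field. Evaluating at the lifted
points for all $\mathfrak m$, we find that the coefficients lie in $R$
(resp.\ $A$). Over $A$ the unstable locus has codimension at least two, so the
first assertion follows.

By (\ref{eq:lead}), $\mR/(t)$ has a filtration whose graded ring is the semigroup
ring. A normal semigroup ring over a field is Cohen-Macaulay \cite{Ho72}. Hence
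$\mR/(t)$ is finitely generated and flat over $\Z$, with Cohen-Macaulay fibres of
dimension $N+1$. On a projective $\Z$-scheme with fibres of dimension $N$, some
power of an ample line bundle has $N+1$ sections without common zero
(\cite[Theorem 8.1]{GLL15}, see also \cite{BE19}). This gives the $s_i$ modulo
$(t)$. Each fibre of $\mR/(t)$ is then free over its polynomial ring. So the
Hilbert function of $\mR/(p,t,s)$ does not depend on $p$, and $\mR/(t,s)$ is free
over $\Z$. We lift the $s_i$ and a basis of this module, and conclude by
Nakayama's lemma and a count of ranks.
\end{proof}

These data involve only finitely many elements of $R$. So we can fix a small
polydisc $U$ around $0$, near whose closure they converge, and put
$U^*=\{t\in U:\prod t_e\neq0\}$, such that for all $t\in U^*$ and all $k$, the
monomials $s^{\mathbf n}y_i$ of level $k$ form a basis of $H^0(M_t,\Theta^k)$.
Let $\Omega_k$ be their exterior product. Then
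\begin{equation}\label{eq:kappa}
\bigwedge_{j\in P_k}\theta_j=\kappa_k\,\Omega_k,\qquad
\kappa_k\text{ holomorphic on }U,\quad\kappa_k(0)=\pm1.
\end{equation}

\section{Asymptotic formula for the Quillen metrics}\label{s3}

Set
\begin{equation}\label{eq:S}\begin{split}
&\gamma(x)=\frac{\Gamma(x)}{\Gamma(1-x)},\qquad
G(x)=\int_0^x\log\gamma(y)\,dy=G(1-x),\\
&S(\alpha)=\sum_{i=0}^3G(u_i)-\sum_{i=1}^3G(\alpha_i)\quad(\alpha\in T),\qquad
\Psi(\alpha)=-\frac12\sum_vS(\alpha_v)\quad(\alpha\in P).
\end{split}\end{equation}
Functions like $S$ are known as classical limits of three-point functions in
conformal field theory \cite{ZZ96}.

\begin{lemma}\label{l:pants}
For $\alpha\in T^\circ$, there is a flat metric $h_\alpha$ of determinant one on
$\mO^2$ over $\PP^1\setminus\{0,1,\infty\}$, and there are orthogonal frames
$(\eta_a^+,\eta_a^-)$ of determinant one, holomorphic for $|x_a|<1$, such that
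\begin{equation}\label{eq:nu}
|\eta_a^\pm|=|x_a|^{\pm\alpha_a/2},\qquad
\eta_a^+(p_a)=\nu_a\mathbf e_a^+,\qquad
\log\nu_a=-\frac12\frac{\partial S}{\partial\alpha_a}.
\end{equation}
Every flat $SU(2)$-bundle with monodromy traces $2\cos\pi\alpha_a$ is isomorphic
to this one. These data are analytic in $\alpha$. When $\alpha\to0$ along a ray,
they converge to a constant metric and constant frames.
\end{lemma}

\begin{proof}
The three nilpotent matrices with kernels $\ell_a$ span $\mathfrak{sl}_2$. So
there are unique traceless $A_a$, linear in $\alpha$, with
$A_a\mathbf e_a^+=\frac12\alpha_a\mathbf e_a^+$ and $\sum A_a=0$. Let $\nabla$ be
the logarithmic connection with these residues. As $0<\alpha_a<1$, there are
holomorphic frames with
$\nabla\eta_a^\pm=\pm\frac12\alpha_a\frac{dx_a}{x_a}\eta_a^\pm$.

No $u_i$ is an integer, so a representation with traces $2\cos\pi\alpha_a$ is
irreducible and is determined by these traces. A unitary one exists because
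$\alpha\in T$. This gives $h_\alpha$. We scale the frames so that the flat
sections $Y_a^\pm=x_a^{\mp\alpha_a/2}\eta_a^\pm$ are orthonormal and $\nu_a>0$.

Along a ray $\epsilon\alpha$, the monodromy matrices are
$1-2\pi i\epsilon A_a+O(\epsilon^2)$, and the $A_a$ have no common eigenvector.
So every limit of the metrics, rescaled to have trace one, is the unique definite
form for which the $A_a$ are Hermitian. This gives the last assertion.

It remains to compute $\nu$. Write $Y_1^+=c'Y_2^++cY_2^-$ along $(0,1)$. Taking
the trace of the product of the first two monodromies, we get
$$\cos\pi\alpha_3=(1-|c|^2)\cos\pi(\alpha_1+\alpha_2)
+|c|^2\cos\pi(\alpha_1-\alpha_2),$$
that is,
\begin{equation}\label{eq:c1}
|c|^2=\frac{\sin\pi u_0\,\sin\pi u_3}{\sin\pi\alpha_1\,\sin\pi\alpha_2}.
\end{equation}
The form $\mathbf e_2^+\wedge\nabla\mathbf e_2^+$ is a nonzero multiple of
$dx/x$. So the functions $\mathbf e_2^+\wedge Y$, for $Y$ flat, solve a second
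order equation with only three singular points. Its exponents are
$\pm\frac{\alpha_1}2$ at $0$, $\frac{\alpha_2}2$ and $1-\frac{\alpha_2}2$ at $1$,
and $\pm\frac{\alpha_3}2$ at $\infty$. Hence
$$\mathbf e_2^+\wedge Y_1^+=\pm\nu_1\,x^{-\alpha_1/2}(1-x)^{\alpha_2/2}\,
{}_2F_1(u_1,-u_2;1-\alpha_1;x).$$
At $x=1$, the left side is asymptotic to $c\,\nu_2^{-1}(1-x)^{\alpha_2/2}$. By
Gauss's formula,
\begin{equation}\label{eq:c2}
|c|=\nu_1\nu_2\,\frac{\Gamma(1-\alpha_1)\Gamma(1-\alpha_2)}
{\Gamma(u_0)\Gamma(1-u_3)}.
\end{equation}
From (\ref{eq:c1}) and (\ref{eq:c2}),
$(\nu_1\nu_2)^2=\gamma(\alpha_1)\gamma(\alpha_2)\gamma(u_0)/\gamma(u_3)$. The
logarithm of the right side is $-(\partial_{\alpha_1}+\partial_{\alpha_2})S$. By
symmetry, we get (\ref{eq:nu}).
\end{proof}

Let $\alpha\in P^\circ$. We give $V_v$ the metric $h_{\alpha_v}$. At $a_0$ we
change the frame $\eta$ by the rule (\ref{eq:hecke}), which replaces $\nu_{a_0}$
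by its inverse. With these conventions, writing $\alpha_a=\alpha_e$ for $a\in e$,
we have for all half-edges and edges
\begin{equation}\label{eq:grad}
|\eta_a^+|/|\eta_a^-|=|x_a|^{\alpha_a},\qquad
\log(\nu_a\nu_{a'})=\partial\Psi/\partial\alpha_e.
\end{equation}
Put $r=1/4$. Let $h^\flat$ be the metric on $V_v$ which agrees with
$h_{\alpha_v}$ outside the discs $|x_a|<r$ and has constant profile inside them.

\begin{lemma}\label{l:cap}
For each vertex $v$,
\begin{equation}\label{eq:cap}
\log\|\sigma_v\|_{h^\flat}
=\sum_{a\text{ at }v}\big(\alpha_a^2\log r-4\alpha_a\log\nu_a\big)-2S(\alpha_v).
\end{equation}
\end{lemma}

\begin{proof}
We vary the three $\alpha_a$ independently. The curvature of $h^\flat$ is
supported on the circles $|x_a|=r$. There it is diagonal, and the difference of the
diagonal entries of $\frac i{2\pi}R$ is $-\alpha_a$ times the uniform probability
measure. Differentiating (\ref{eq:grad}), we find that the difference of the
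diagonal entries of $h^{-1}\dot h$ is $2\dot\alpha_a\log r-4\operatorname{Re}c_a$,
where $c_a$ is the $\eta_a^+$-component of $\dot\eta_a^+$. The function $c_a$ is
holomorphic on the disc, and $c_a(p_a)=\dot\nu_a/\nu_a$. By (\ref{eq:anom}),
$$d\log\|\sigma_v\|_{h^\flat}
=\sum_a\alpha_a\big(2\log r\,d\alpha_a-4\,d\log\nu_a\big).$$
By (\ref{eq:nu}), the two sides of (\ref{eq:cap}) differ by a constant.

Let $\alpha_v\to0$ along a ray. If $V_v=\mO^2$, then $h^\flat$ tends to a constant
metric, and both sides tend to $0$. At the marked vertex, $\alpha_{a_0}\to1$, and
the limit metric splits $V_v$ as $\mO(-1)\oplus\mO$. This splitting differs from
the one over $\Z$ by a unipotent automorphism, which acts trivially on $\mL$. The
bundle $J^{-1}=\mO(1)$ has an integral basis of sections $1,x$, where $x=x_{a_0}$,
with $\|1\|=\nu_{a_0}^2/\max(|x|,r)$. So
$\|\langle1,x\rangle\|=\nu_{a_0}^4/r$. By (\ref{eq:del}), both sides of
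(\ref{eq:cap}) tend to $\log r-4\log\nu_{a_0}$.
\end{proof}

For $t\in U^*$ and $w\in(\C^*)^N$, glue the $V_v$ by (\ref{eq:glue}) along the
necks $\{|x_a|,|x_{a'}|\leq r\}$ of $X_t$, using the holomorphic frames
$\eta^\pm_a$. Constant transitions on the necks parametrize the relative Picard
group near the origin. So after multiplying the gluings by holomorphic scalars
$1+O(t)$, we get a bundle $E(\alpha,w,t)$ with determinant $\Lambda$.

If $|w_e|=|t_e|^{\alpha_e}$ for all $e$, the $h_{\alpha_v}$ define a flat metric
on $\End E(\alpha,w,t)$. Putting $t_e=e^{\tau_e}$ and
$w_e=e^{i\vartheta_e+\alpha_e\tau_e}$ with $\vartheta\in\R^N$ fixed, we get a
leaf, which we call a \emph{regular leaf of weight} $\alpha$. By Lemma
\ref{l:pants}, a projectively flat bundle lies on a regular leaf if it is
irreducible on each pair of pants. This fails only on a proper real analytic
subset of the connected stable locus. So the regular leaves are dense in each
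$M_t$.

\begin{prop}\label{p:asym}
Fix $\alpha\in P^\circ$ and $j\in P_k$. As $t\to0$, uniformly on the regular
leaves of weight $\alpha$,
\begin{equation}\label{eq:asym}
\log\|\theta_j\|=\sum_e\Big(\frac{k\alpha_e^2}2-j_e\alpha_e\Big)\log|t_e|
+k\Psi(\alpha)+\langle j-k\alpha,\nabla\Psi(\alpha)\rangle+o(1).
\end{equation}
\end{prop}

\begin{proof}
Both sides are additive under products, so we may assume that $\theta_j$ is one
of the generators. Put $t_e=w_ez_e$. On our leaves, $(w,z)\to0$. We study
$E(\alpha,w,t)$ for all small $(w,z)$.

\emph{Step 1: a model at $(w,z)=0$.} Replace each node of $X_0$ by a chain of two
lines with coordinates $\xi_1,\xi_2$, and smooth its three nodes by
$$x_a\xi_1=w_ez_e,\qquad\xi_1^{-1}\xi_2^{-1}=w_e,\qquad\xi_2x_{a'}=z_e.$$
This family of nodal curves extends $X_t$. The bundle $E$ extends to it, with the
following frames near the three nodes:
$$(\eta_a^+,\eta_a^-),\qquad
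(\xi_1\eta_a^+,\xi_1^{-1}\eta_a^-)=(\xi_2^{-1}\eta_{a'}^-,-\xi_2\eta_{a'}^+),
\qquad(\eta_{a'}^+,\eta_{a'}^-).$$
Where all $w_e\neq0$, it is a pull-back from $X_t$. If moreover $z=0$, it is the
pull-back of the bundle (\ref{eq:glue}) on $X_0$. Let $\sigma_1$ be a generator of
$\mL$ near $(w,z)=0$.

\emph{Step 2: the norm of a generator.} For each edge, fix a smooth function
$\chi(\log|\xi|)$ equal to $\alpha_e\log r$ for $|\xi|\leq\frac12$ and to
$-2\log|\xi|$ for $|\xi|\geq2$. Let $h'$ agree with $h^\flat$ outside the necks,
and have profile $\chi(\log|\xi_1|)$ in the frame $\eta_a$ and $\chi(\log|\xi_2|)$
in the frame $\eta_{a'}$. These prescriptions agree near the middle node, and $h'$
is smooth near all the nodes. Its corners lie on fixed circles, and smoothing them
changes the Quillen norm by a constant factor. By Lemma \ref{l:cont},
$\log\|\sigma_1\|_{h'}$ is continuous. The sum of the Dirichlet integrals over the
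necks is $D(h')=-4\sum_e\log|w_e|+\text{const}$.

For $z=0$ and all $w_e\neq0$, (\ref{eq:profile}) and (\ref{eq:norm}) give
$$\log\|\sigma\|_{h'}+D(h')=\sum_v\log\|\sigma_v\|_{h^\flat}.$$
Thus on $z=0$ we have $\sigma=\mu(w)\prod w_e^4\,\sigma_1$, where $\mu$ is
holomorphic and nonzero at $0$. Use this formula to define $\sigma$ for all $z$.
By continuity, the last identity then holds up to $o(1)$ as $(w,z)\to0$.

On a regular leaf, we may replace $h'$ by the flat metric $h$, by
(\ref{eq:profile}). We have $D(h)=2\sum_e\alpha_e^2\log(r/|t_e|)$. By
(\ref{eq:grad}) and Lemma \ref{l:cap},
\begin{equation}\label{eq:sigma}
\frac14\log\|\sigma\|=\frac12\sum_e\alpha_e^2\log|t_e|+\Psi(\alpha)
-\langle\alpha,\nabla\Psi(\alpha)\rangle+o(1).
\end{equation}

\emph{Step 3: $\theta_j\neq0$ for small $(w,z)$ with $t\in U^*$.} Otherwise, there
are nonzero sections $s$ of $\pi^*E\otimes F$ for a sequence $(w,z)\to0$.
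Normalize them to have supremum one outside the necks. Up to constants tending to
$\pm1$, the transition function of $F$ is $1$ on an occupied neck and $x_a/t_e$
on the others. Write $s_a^\pm=\sum_ns^\pm_{a,n}x_a^n$. Up to such constants, for
$n\in\Z$,
$$s^-_{a',-n}=w_et_e^{2n}s^+_{a,n}\ \ \text{(occupied)},\qquad
s^-_{a',-n-1}=w_et_e^{2n+1}s^+_{a,n}\ \ \text{(unoccupied)},$$
and the same holds with $a$ and $a'$ exchanged.

We have $|s^\pm_{a,n}|\leq Cr^{-n}$ by Cauchy's estimate. Read these relations as
formulas for the left side if $n\geq0$, and for $s^+_{a,n}$ if $n<0$. Since
$w_e\to0$ and $t_e/w_e\to0$, all the polar parts tend to zero, locally uniformly
away from the $p_a$. Also $s^-_{a,0}\to0$ for occupied $a$. So a subsequence
converges to a nonzero element of the kernel of one of the maps
(\ref{eq:acyclic}), a contradiction.

\emph{Step 4: conclusion.} The family of Step 1 is induced by a holomorphic map
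to an algebraic parameter space, built from Hilbert and Quot schemes, for bundles
of determinant $\Lambda$ on semistable models of $X$. On this space $\theta_j$ is
algebraic and regular where $\prod t_e\neq0$. So $\theta_j/\sigma^{k/4}$ is
meromorphic at $(w,z)=0$. By Step 3, it is a Laurent monomial in $(w,z)$ times a
unit. It is holomorphic where all $w_e\neq0$, and on $z=0$ it is given by
(\ref{eq:lead}). Therefore
\begin{equation}\label{eq:ratio}
\theta_j/\sigma^{k/4}=\pm\prod_e(\nu_a\nu_{a'}/w_e)^{j_e}\big(1+O(w,z)\big).
\end{equation}
From (\ref{eq:grad}), (\ref{eq:sigma}) and (\ref{eq:ratio}), we get
(\ref{eq:asym}).
\end{proof}

We give $\det H^0(M_t,\Theta^k)$ the norm
$$\|\varsigma_1\wedge\dots\wedge\varsigma_{n_k}\|_t
=\sup_{E_1,\dots,E_{n_k}\in M_t}\big\|\det\big(\varsigma_j(E_i)\big)\big\|.$$
For a holomorphic family of sections, its logarithm is psh in $t$. Indeed the norm
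is continuous, and we can take the supremum over $n_k$-tuples of leaves and use
Proposition \ref{p:leaf}. Set
\begin{equation}\label{eq:Phi}
\Phi_k(t)=\frac1{kn_k}\Big(\log\Big\|\bigwedge_j\theta_j\Big\|_t
+\sum_{j\in P_k}\sum_e\frac{j_e^2}{2k}\log|t_e|\Big).
\end{equation}
Let $\mathbb T_\varrho=\{|t_e|=\varrho\text{ for all }e\}$, and let
$\overline\Psi$ be the mean of $\Psi$ on $P$.

\begin{prop}\label{p:det}
Each $\Phi_k$ extends to a psh function on $U$, and
\begin{equation}\label{eq:bounds}
\liminf_{k\to\infty}\Phi_k(0)\geq\overline\Psi,\qquad
\lim_{\varrho\to0}\ \limsup_{k\to\infty}\ \sup_{\mathbb T_\varrho}\Phi_k
\leq\overline\Psi.
\end{equation}
\end{prop}

\begin{proof}
On a regular leaf of weight $\alpha$, define $\beta_j$ by
\begin{equation}\label{eq:beta}
\log\|\theta_j\|+\sum_e\frac{j_e^2}{2k}\log|t_e|
=\frac k2\sum_e\Big(\alpha_e-\frac{j_e}k\Big)^2\log|t_e|+\beta_j.
\end{equation}
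Then $\beta_j$ is psh in $\tau=\log t$, and it is additive under products of
sections. By Proposition \ref{p:asym}, it tends to
$$L_j(\alpha)=k\Psi(\alpha)+\langle j-k\alpha,\nabla\Psi(\alpha)\rangle,$$
which is additive too. Let $b_j(\alpha,\varrho)$ be the supremum of $\beta_j$ over
$\mathbb T_\varrho$ and over all leaves of weight $\alpha$.

For $\mathbf v\in\R_{>0}^N$, $\beta_j$ is bounded above on each half-plane
$\tau^0+s\mathbf v$, $\operatorname{Re}s\leq0$, by Proposition \ref{p:asym} and
compactness. By the Phragm\'en-Lindel\"of principle,
$\beta_j\leq b_j(\alpha,\varrho)$ whenever all $|t_e|\leq\varrho$. So
$b_j(\alpha,\varrho)$ decreases to $L_j(\alpha)$ as $\varrho\to0$. By Dini's
theorem, the convergence is locally uniform on $P^\circ$.

We apply this to the finitely many generators. By additivity, we get a constant
$C$, and for each compact $Q\subset P^\circ$ a function
$\epsilon_Q(\varrho)\to0$, such that for \emph{all} $(k,j)$,
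\begin{equation}\label{eq:unif}
\beta_j\leq Ck\ \text{ over }U^*,\qquad
\beta_j\leq L_j(\alpha)+k\epsilon_Q(\varrho)\ \text{ over }\mathbb T_\varrho
\text{ if }\alpha\in Q.
\end{equation}
By density of the regular leaves, the left side of (\ref{eq:beta}) is at most $Ck$
on $M_t$.

Now let $j/k$ stay in a compact subset of $P^\circ$, and let
$t\in\mathbb T_\varrho$. If $\alpha$ is at a fixed distance from $j/k$, the right
side of (\ref{eq:beta}), divided by $k$, tends to $-\infty$ as $\varrho\to0$. For
$\alpha$ near $j/k$, we use the second bound in (\ref{eq:unif}). So the left side
of (\ref{eq:beta}) is at most $k(\Psi(j/k)+o(1))$ on $M_t$, where $o(1)$ is
uniform in $(k,j)$ as $\varrho\to0$. We have
$\|\bigwedge\theta_j\|\leq n_k!\prod\sup\|\theta_j\|$ and $\log n_k!=o(kn_k)$. So
$\Phi_k$ is bounded above, hence extends to $U$, and the second inequality in
(\ref{eq:bounds}) holds.

For the first inequality, fix $k$. For each $i\in P_k$, choose a regular leaf
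$E_i$ of weight $\alpha^i$ with $|\alpha^i-i/k|<1/(2k)$, and take
$\tau=(s,\dots,s)$. By (\ref{eq:beta}) and Proposition \ref{p:asym}, the diagonal
term dominates $\det(\theta_j(E_i))$ as $\operatorname{Re}s\to-\infty$. Hence the
subharmonic function
$$\log\|\det(\theta_j(E_i))\|+\sum_{i\in P_k}\Big(\frac{|i|^2}{2k}
-\frac k2\Big|\alpha^i-\frac ik\Big|^2\Big)\operatorname{Re}s$$
tends to $\sum_iL_i(\alpha^i)$, uniformly in $\operatorname{Im}s$. By
Phragm\'en-Lindel\"of, its supremum on the line $\operatorname{Re}s=\log\varrho$
is at least this limit. Let $\alpha^i\to i/k$ along a segment in $P^\circ$. On
such a segment $\nabla\Psi$ grows at most logarithmically, so
$L_i(\alpha^i)\to k\Psi(i/k)$. We get
$$\sup_{\mathbb T_\varrho}\Phi_k\geq\frac1{n_k}\sum_{i\in P_k}\Psi(i/k).$$
As $\varrho\to0$, the left side tends to $\Phi_k(0)$. This completes the proof of
(\ref{eq:bounds}).
\end{proof}

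\section{Formula for the height}\label{s4}

We first relate the bases of Section \ref{s2} to the Deligne pairing.

\begin{lemma}\label{l:HS}
For $t\in U^*$,
\begin{equation}\label{eq:HS}
\lim_{k\to\infty}\frac{\log\|\Omega_k\|_t}{kn_k}
=\frac{\log\|\langle s_0,\dots,s_N\rangle\|_t}{k_0^{N+1}(N+1)\deg\Theta}.
\end{equation}
\end{lemma}

\begin{proof}
By Berman and Boucksom \cite[Corollary A]{BB10}, applied on a resolution of $M_t$,
a change of continuous psh metric changes the left side by minus the normalized
Monge-Amp\`ere energy. By (\ref{eq:energy}), the right side changes in the same
way. So it is enough to show that $\log\|\Omega_k\|=o(kn_k)$ for the weight
$\psi=\log\max|s_i|$.

For this weight, the sections $s^{\mathbf n}y_i$ are uniformly bounded, which
gives the upper bound. Pull back the Haar measure of the torus
$|s_0|=\dots=|s_N|$ to a probability measure on $M_t$. Then $\|\Omega_k\|^2$ is at
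least the Gram determinant of the $s^{\mathbf n}y_i$. Set $s_0=1$, and let $W$ be
the matrix-valued function on the torus obtained by averaging
$(y_i\overline y_l)$ over the fibres. The Gram matrix is the compression of $W$ to
the span of $n_k$ orthonormal monomial vectors.

The function $W$ is bounded, and $\det W$ is a constant times the modulus of the
discriminant of $(y_i)$, which is a nonzero polynomial. So $\log W$ is integrable.
By Jensen's inequality, the logarithm of the Gram determinant is at least the
trace of the compression of $\log W$, hence at least $-n_k\int\|\log W\|$.
\end{proof}

Set
\begin{equation}\label{eq:const}\begin{split}
&Z(s)=\sum_{n\geq1}\frac{\varepsilon_n}{n^s},\qquad
a_n=\sum_{m\geq1,\ m\neq n}\frac{\log(m/n)}{m^2-n^2},\\
&c_{g,d}=\frac{g-1}{\pi^2Z(2g-2)}\sum_{n\geq1}\frac{\varepsilon_na_n}{n^{2g-2}}.
\end{split}\end{equation}
Thus $Z(s)=\zeta(s)$ for even $d$, and $Z(s)=(1-2^{1-s})\zeta(s)$ for odd $d$. The
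summand of $a_n$ is positive, symmetric in $m,n$, and decreasing in $n$. So $a_n$
is positive and decreasing, and $c_{g,d}>0$.

\begin{lemma}\label{l:int}
Let $\Gamma$ be a cycle of length $2g-2$ with opposite vertices joined. Then
\begin{equation}\label{eq:closed}
-\overline\Psi=c_{g,d}=\frac{g-1}{\pi^2Z(2g-2)}
\Big(g\,Z'(2g)-\sum_{i=1}^g\zeta'(2i)\,Z(2g-2i)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The functions $\phi_n(x)=\sqrt2\sin\pi nx$ are orthonormal on $[0,1]$, and
$\phi_n(1-x)=(-1)^{n+1}\phi_n(x)$. Put
$$\Pi_n(\alpha)=\phi_n(\alpha_1)\phi_n(\alpha_2)\phi_n(\alpha_3)
=\frac1{\sqrt2}\sum_{i=0}^3\sin2\pi nu_i.$$
The Fourier series of the fractional part gives, in $L^2([0,1]^3)$,
\begin{equation}\label{eq:1T}
1_T=\sum_{n\geq1}\frac{\sqrt2}{\pi n}\,\Pi_n.
\end{equation}
We have $d\alpha=2\,du_1du_2du_3$, and
$S=\sum_{i=0}^3G(u_i)-\sum_{i=1}^3G(u_0+u_i)$ is symmetric in $u_0,\dots,u_3$.
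Integrating out two variables and using $G(x)=G(1-x)$, we get
\begin{align*}
\int_TS\,\Pi_n\,d\alpha
&=4\sqrt2\int\big(G(u_0)+3G(u_1)-3G(u_0+u_1)\big)\sin(2\pi nu_0)\,du\\
&=\sqrt2\int_0^1G(x)\Big((1-2x)\sin2\pi nx+\frac3{\pi n}\cos2\pi nx\Big)dx.
\end{align*}
By Kummer's series for $\log\Gamma$,
$$G(x)=\sum_{m\geq1}\frac{l_m}{\pi^2m^2}(1-\cos2\pi mx),\qquad
l_m=\log(2\pi m)-\Gamma'(1).$$
The integral of $1-\cos2\pi mx$ against the last bracket is
$\frac{m^2}{\pi n(m^2-n^2)}$ for $m\neq n$, and $-\frac3{4\pi n}$ for $m=n$. Since
$\sum_{m\neq n}(m^2-n^2)^{-1}=\frac3{4n^2}$, we obtain
\begin{equation}\label{eq:Sn}
\int_TS\,\Pi_n\,d\alpha=\frac{\sqrt2}{\pi^3n}\sum_{m\neq n}\frac{l_m-l_n}{m^2-n^2}
=\frac{\sqrt2}{\pi n}\cdot\frac{a_n}{\pi^2}.
\end{equation}

Each variable $\alpha_e$ occurs at two distinct vertices. So by Cauchy-Schwarz,
the integral of a product of functions of the $\alpha_v$ is continuous for their
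$L^2$-norms, and we may insert (\ref{eq:1T}) term by term. The graph stays
connected when a vertex $v$ is removed, so all the indices $n$ must agree. Hence
$$\operatorname{vol}(P)=\sum_n\varepsilon_n\Big(\frac{\sqrt2}{\pi n}\Big)^{2g-2},
\qquad\int_PS(\alpha_v)\,d\alpha
=\sum_n\varepsilon_n\Big(\frac{\sqrt2}{\pi n}\Big)^{2g-2}\frac{a_n}{\pi^2}.$$
Summing over $v$, we get the first equality in (\ref{eq:closed}).

By partial fractions, and the expansions of $\cot$ and $1/\sin$,
$$\sum_{n\neq m}\frac{\varepsilon_n}{n^{2g-2}(m^2-n^2)}
=\sum_{i=1}^g\frac{Z(2g-2i)}{m^{2i}}-\Big(g-\frac34\Big)\frac{\varepsilon_m}{m^{2g}}.$$
Multiply by $\log m$ and sum over $m$. The terms with $\log n$ in
(\ref{eq:const}) add $\frac34Z'(2g)$. This gives the second equality.
\end{proof}

\begin{thm}\label{t:main}
For all $g\geq2$ and all $d$, the function $\sH$ is the constant $c_{g,d}$. In
particular, for every smooth projective curve of genus $g$ over $\mO_K$ and every
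line bundle $\Lambda$ of degree $d$ on it,
\begin{equation}\label{eq:main}
\hgt(\mM)=\frac{g-1}{\pi^2Z(2g-2)}
\Big(g\,Z'(2g)-\sum_{i=1}^g\zeta'(2i)\,Z(2g-2i)\Big).
\end{equation}
\end{thm}

\begin{proof}
Let $\Gamma$ be arbitrary. Let $f_k$ be defined as in (\ref{eq:Phi}), with
$\Omega_k$ in place of $\bigwedge\theta_j$. It is psh on $U^*$, and by
(\ref{eq:kappa}),
$$f_k=\Phi_k-\frac{\log|\kappa_k|}{kn_k}.$$
So $f_k$ is locally bounded above outside $\{\kappa_k=\prod t_e=0\}$, which has
codimension two. Hence it extends to a psh function on $U$. We have
$f_k(0)=\Phi_k(0)$, and the mean of $\log|\kappa_k|$ on $\mathbb T_\varrho$ is
nonnegative. So
\begin{equation}\label{eq:mean}
\Phi_k(0)\leq\operatorname{mean}_{\mathbb T_\varrho}f_k
\leq\sup_{\mathbb T_\varrho}\Phi_k.
\end{equation}
Over a fixed torus, the sections $s^{\mathbf n}y_i$ have norm at most $C^k$. By
the maximum principle, the $f_k$ are locally uniformly bounded above on $U$.

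Suitable powers of $\langle s_0,\dots,s_N\rangle$ and of $\delta$ differ by a unit
of $A$. By Lemma \ref{l:HS}, after shrinking $U$, the $f_k$ converge pointwise on
$U^*$ to
\begin{equation}\label{eq:f}
f=-\sH+\sum_ec_e\log|t_e|+f_0,
\end{equation}
where $c_e\in\R$, and $f_0$ is pluriharmonic on $U$ with $f_0(0)=0$. By
compactness of psh functions, they also converge in $L^1_{\rm loc}$. Their means
on tori are convex in the logarithms of the radii, so these means converge too. By
(\ref{eq:bounds}) and (\ref{eq:mean}), the mean of $f$ on $\mathbb T_\varrho$
tends to $\overline\Psi$ as $\varrho\to0$.

By Proposition \ref{p:H}, $f$ is pluriharmonic on $U^*$. Being locally bounded
above on $U$, it is the sum of a pluriharmonic function on $U$ and a nonnegative
combination of the $\log|t_e|$. Its means stay bounded, so this combination is
zero, and $f(0)=\overline\Psi$.

Since $H^1(\Mg(\C),\R)=0$, $\sH$ is the real part of a holomorphic function
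$\widetilde\sH$ on $\Mg(\C)$. As $\widetilde\sH$ is single-valued on $U^*$, all
$c_e$ vanish in (\ref{eq:f}). So $\widetilde\sH$ extends holomorphically near the
point $X_0$ of the Deligne-Mumford compactification, and
$\sH(X_0)=-\overline\Psi$.

Every irreducible boundary divisor contains such a point, for a suitable $\Gamma$.
By the Hartogs-Thullen theorem, a holomorphic function which extends across an
open part of an irreducible divisor extends across the whole divisor. So
$\widetilde\sH$ extends to the compactification, and it is constant. By Lemma
\ref{l:int}, $\sH=c_{g,d}$. By Proposition \ref{p:H}, we get (\ref{eq:main}).
\end{proof}

From (\ref{eq:witten}), (\ref{eq:const}) and Theorem \ref{t:main}, we get
(\ref{eq:arwitten}).

\medskip
\noindent{\bf Example}: Let $g=2$ and $d=0$. Then $M=\PP^3$ and $\Theta=\mO(1)$.
For the Quillen metric,
$$\frac{\widehat c_1(\Theta)^4}{[K:\Q]}
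=\frac23\Big(\frac{\zeta'(4)}{\zeta(4)}-\frac{\zeta'(2)}{\zeta(2)}\Big)
=0.3375\ldots$$

Let $K'/K$ be finite. Let $E$ be a bundle of rank two and determinant $\Lambda$ on
$X_{\mO_{K'}}$, semistable on all fibres and stable on the generic fibre. Give it
projectively flat metrics. By the arithmetic Riemann-Roch theorem
\cite{De87,GS92}, the height for $\mL=\Theta^4$ of the corresponding point of
$\mM$ is
$$\widehat\Delta(E)=\frac{\widehat{\deg}\big(4\widehat c_2(E)-\widehat c_1(E)^2\big)}
{[K':\Q]}.$$
The arithmetic Bogomolov inequality \cite{Mo94,So94} says that
$\widehat\Delta(E)\geq0$.

\begin{cor}\label{c:bog}
For each $\epsilon>0$, there is a proper closed subset of $\mM_K$ outside which
all such bundles, over all $K'$, satisfy
$\widehat\Delta(E)\geq4c_{g,d}-\epsilon$. Moreover,
$$c_{g,d}\sim\frac g{\pi^2}\sum_{m\geq2}\frac{\log m}{m^2-1}\qquad(g\to\infty).$$
\end{cor}

\begin{proof}
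For a relatively ample line bundle with a semipositive metric, the essential
minimum of the height is at least the normalized height of the variety
\cite[Theorem 5.2]{Zh95}. We apply this with Theorem \ref{t:main}. The asymptotic
formula comes from the term $n=1$ in (\ref{eq:const}).
\end{proof}

\begin{rem}
The first assertion of Theorem \ref{t:main} also applies to a curve over $K$ with
bad reduction. Take any projective model of $(M,\Theta)$ which agrees with $\mM$
at the primes of good reduction. Computing with $\delta$, we find that its
normalized height is $c_{g,d}$ plus a rational combination of the logarithms of
the bad primes. We do not compute these coefficients, which depend on the model.
\end{rem}

\end{document}
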